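\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\B{\mathbb B}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\R{\mathbb R}
\def\O{\mathcal O}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\title[The Greene--Krantz conjecture]{The Greene--Krantz conjecture for
domains without analytic discs in the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32M05, 32F45, 32T25}

\keywords{Automorphism group, finite type, Kobayashi metric, analytic
disc, holomorphic vector field}

\begin{document}

\begin{abstract} If a smooth bounded pseudoconvex domain in $\C^n$ has
noncompact automorphism group, then either it is of finite type, or its
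boundary contains an analytic disc.
\end{abstract}

\maketitle

\section{Introduction and results}

R. E. Greene and S. G. Krantz \cite{GK} conjectured that an orbit of the
automorphism group of a smooth bounded pseudoconvex domain can accumulate
only at boundary points of finite type. This would remove the type
hypothesis from classification theorems such as that of E. Bedford and
S. Pinchuk \cite{BP}; see the survey \cite{IK}.

We shall confirm the conjecture, in every dimension, for the domains $D$
such that
$$
\begin{array}{l}
D\subset\C^n\mbox{ is bounded, pseudoconvex and $C^\infty$-smooth, and}\\
\mbox{every holomorphic map }\D\to\partial D\mbox{ is constant.}
\end{array}\leqno(*)
$$
Here $\D$ is the unit disc and $n\ge2.$ The type of $x\in\partial D$ is the
supremum of $\nu(r\circ\gamma)/\nu(\gamma)$ over the nonconstant holomorphic
germs $\gamma:(\C,0)\to(\C^n,x),$ where $r$ is a defining function and $\nu$
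is the order of vanishing at $0$ \cite{DA}. Condition $(*)$ allows points of
infinite type, of arbitrary flatness. It holds, for instance, on all
smooth bounded pseudoconvex domains with property (P) (cf. \cite{Sib}).

Let $d_D$ be the distance to $\partial D,$ and let $c_D,$ $l_D$ and
$\kappa_D$ stand for the Carath\'eodory distance, the Lempert function and
the Kobayashi--Royden metric. On a smooth bounded convex domain,
\begin{equation}\label{conv}
\frac12\log\frac{d_D(z)}{d_D(w)}\le c_D(z,w)\le l_D(z,w)\le
\frac12\log\frac{C}{d_D(z)d_D(w)};
\end{equation}
see N. Nikolov \cite{Nik}, where the lower bound is extended, with the factor
$1/4,$ to $\C$-convex domains. Estimates of this kind are the basis of the
earlier work closest to ours. A. Zimmer \cite{Z1} proved the conjecture for
convex domains, provided that the orbits accumulate at two different closed
complex faces, or that an orbit stays within bounded Kobayashi distance of
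every point of a normal segment. For convex domains in $\C^2$ see also
\cite{KK}.

The lower bound in \eqref{conv} has no counterpart on general smooth
pseudoconvex domains. There $\kappa_D$ may grow more slowly than $1/d_D$ in
the normal direction \cite{FL}, and the Kobayashi distance may even be
incomplete \cite{Edi}. What remains under $(*)$ is that
\begin{equation}\label{om}
\kappa_D(z;v)/|v|\to\infty\quad\mbox{as }z\to\partial D,
\mbox{ uniformly in }v\ne0,
\end{equation}
with no rate. This turns out to be enough.

\begin{theorem}\label{main} If $D$ satisfies $(*)$ and $\Aut(D)$ is not
compact, then every boundary point of $D$ is of finite type.
\end{theorem}

Nothing is assumed about convexity, the rank of the Levi form, the regularity
of the Bergman projection, or the way in which the orbits approach
$\partial D.$

\begin{corollary}\label{cor} Let $D$ be a smooth bounded pseudoconvex domain.

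\noindent{\rm(a)} If the set of points of infinite type is nonempty and has
zero two-dimensional Hausdorff measure, then $\Aut(D)$ is compact.

\noindent{\rm(b)} If $(*)$ holds, $\Aut(D)$ is not compact and the Levi form
has at most one zero eigenvalue at each point, then $D$ is biholomorphic to
$\{|z_1|^2+\dots+|z_{n-1}|^2+|z_n|^{2m}<1\}$ for some $m\in\mathbb N.$

\noindent{\rm(c)} If $(*)$ holds and an orbit accumulates at two different
boundary points, then $D$ is biholomorphic to
$\{\im z_1>P(z_2,\dots,z_n)\}$ for a real weighted homogeneous polynomial $P.$
\end{corollary}

\noindent\textsc{Remark.} Theorem \ref{main} is not the whole conjecture.
It shows that the boundary of a counterexample must contain an analytic
disc, and we prove nothing about such domains.
\smallskip

The theorem follows from four propositions. {\it In all of them $D$ satisfies
$(*)$ and $\Aut(D)$ is not compact.} The flow of a holomorphic vector field
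$X$ in complex time $\tau$ is denoted by $u_\tau,$ and $JF=\det F'.$

The idea of obtaining a flow from translations in a scaling limit comes from
\cite{BP} (cf. also \cite{IK}). No scaling limit is available here, so we
rescale in the normal direction only. The main point of the first
proposition is the Jacobian bound, which replaces the lower bound in
\eqref{conv}.

\begin{proposition}\label{field} There is a holomorphic vector field $X$ on
$D,$ with $|X|\le Cd_D^{-C},$ such that $u_\tau:D\to D$ is defined for
$\im\tau\ge0$ and $u_t\in\Aut(D)$ for $t\in\R.$ All the orbits $u_{is}(z)$
approach $\partial D$ as $s\to+\infty,$ and for some $z^0\in D,$
\begin{equation}\label{jac}
|Ju_{is}(z^0)|\ge c\,s^{-C},\quad s\ge1.
\end{equation}
\end{proposition}

Under Condition R, the next fact is contained in D. Barrett's theorem
\cite{Bar} on the smoothness of the action of $\Aut(D).$ We use \eqref{om}
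instead.

\begin{proposition}\label{reg} The field $X$ belongs to
$C^\infty(\overline D),$ and its flow in real time is tangent to $\partial D.$
\end{proposition}

Near one of its zeros, $X$ looks like the parabolic field of an ellipsoid.

\begin{proposition}\label{form} There are $x\in\partial D$ and affine
coordinates $z=(z_1,\tilde z)$ centered at $x,$ in which $D$ has a defining
function $-\im z_1+O(|z|^2)$ and, after multiplying $X$ by a positive
constant,
\begin{equation}\label{nf}
X(z)=z_1\,(z_1,\ z_1b+A\tilde z)+O(|z|^3)
\end{equation}
for a vector $b\in\C^{n-1}$ and a matrix $A.$
\end{proposition}

The orbit below is an analogue of the parabolic curves of M. Hakim
\cite{Hak}.

\begin{proposition}\label{type} There are $z^*\in D$ and $\alpha>0$ such that
the points $p_t=u_t(z^*)$ tend to $x$ as $t\to\pm\infty,$ and for $t\ge2,$
$$|p_t|\le Ct^{-1}\log^nt,\qquad d_D(p_t)\asymp t^{-2},\qquad
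\|u_t'(z^*)\|\le Ct^{-\alpha}.$$
Moreover, $x$ is of finite type.
\end{proposition}

\section{Proofs}

The letters $c,C$ denote positive constants which may change from line to
line. Fix a defining function $r\in C^\infty(\C^n)$ and put $d=-r,$ so that
$d\asymp d_D$ on $D.$ We write
$\partial r(z)v=\sum_j r_{z_j}(z)v_j$ and $Xr=\partial r\,X,$ and $L_f$ is the
Levi form of $f.$ Pseudoconvexity implies that, on bounded subsets of $\C^n,$
\begin{equation}\label{levi}
L_r(z;v)\ge-C\big(|r(z)||v|^2+|\partial r(z)v||v|\big).
\end{equation}

By \cite{DF}, there are $\eta\in(0,1)$ and a plurisubharmonic function
$\varrho$ on $D$ with $-\varrho\asymp d^\eta.$ By the maximum principle and
$(*),$ {\it a locally uniform limit of holomorphic maps from a domain into $D$
either maps into $D,$ or is a constant in $\partial D.$} In particular,
$$\omega(\lambda):=\sup\{|\phi'(0)|:\phi\in\O(\D,D),\ d(\phi(0))\le\lambda\}
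\to0\quad\mbox{as }\lambda\to0,$$
which is \eqref{om}. The Hopf lemma for $\varrho\circ\phi$ gives
\begin{equation}\label{hopf}
d(\phi(\zeta))\ge c_K(1-|\zeta|)^{1/\eta}\quad\mbox{if }\phi\in\O(\D,D),\
\phi(0)\in K\Subset D.
\end{equation}

Fix a closed ball $B\subset D.$ If $F\in\O(D,D)$ and
$\eps=\min_Bd\circ F,$ then
\begin{equation}\label{har}
c\,\eps\,d(z)^{1/\eta}\le d(F(z))\le C\eps^{\eta/(2n+1)}/d(z),\quad z\in D.
\end{equation}
Indeed, every positive superharmonic function $v$ on $D$ satisfies
$v(z)\ge c\,d(z)\int_Dvd\,dV,$ by the Riesz representation and the standard
bounds for the Green function and the Poisson kernel. Taking
$v=-\varrho\circ F$ and integrating over $B$ gives the first inequality. If
$\lambda=d(F(z)),$ then $d\circ F\ge\lambda/2$ on the ball of radius
$c\lambda d(z)$ about $z,$ by the Cauchy estimates. Integrating over this
ball, we get $\eps^\eta\ge c(\lambda d(z))^{2n+1},$ which is the second
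inequality.

The next lemma is a quantitative form of a known fact: along a complex
manifold in a pseudoconvex boundary, the angle of the normal is pluriharmonic
(cf. \cite{BS}).

\begin{lemma}\label{angle} Let $\Psi$ be a holomorphic map into $\C^n$ near
$a\in\C^m,$ and let $T\in\C^n.$ Put $Q=\partial r(\Psi)T$ and $\theta=\arg Q,$
and assume that $|Q(a)|\ge1/4.$ If the derivatives of $r\circ\Psi$ of order
$0,1,2$ at $a$ are bounded by $\mu,$ then
$$|L_\theta(a;e)|\le C\sqrt\mu,\quad|e|=1.$$
Here $C$ depends only on $D$ and on bounds for $T$ and the $2$-jet of $\Psi$
at $a.$
\end{lemma}

\noindent{\it Proof.} We may assume that $\mu\le1.$ Choose a holomorphic
quadratic polynomial $g$ with $\re g(a)=0$ and
$$\theta+\im g=\pi/2+L_\theta(a;z-a)+O(|z-a|^3).$$
Then $\re(Qe^g)=-|Q(a)|L_\theta(a;z-a)+O(|z-a|^3).$ For $s\in[-1,1]$ put
$\Psi_s=\Psi+se^gT.$ At the level of $2$-jets at $a,$
$$r\circ\Psi_s=r\circ\Psi+2s\re(Qe^g)+O(s^2).$$
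So $r\circ\Psi_s$ and its gradient at $a$ are $O(\mu+s^2),$ and \eqref{levi}
yields $sL_\theta(a;e)\le C(\mu+s^2).$ Take $s=\pm\sqrt\mu,$ or let
$s\to\pm0$ if $\mu=0.$
\smallskip

\noindent{\it Proof of Proposition \ref{field}.} {\it Step 1: the field.} By
H. Cartan's theorem and $(*),$ there are $\varphi_k\in\Aut(D)$ converging
locally uniformly to a point $p\in\partial D.$ Let $d\circ\varphi_k$ attain
its minimum $\eps_k$ over $B$ at $z^k.$ We may assume that $z^k\to z^0.$ Put
$q_k=\varphi_k(z^k),$ let $T_k$ be the shortest vector with
$\partial r(q_k)T_k=i/2,$ and set
$$X_k=\eps_k(\varphi_k')^{-1}T_k,\qquad
u^k_\tau(z)=\varphi_k^{-1}(\varphi_k(z)+\eps_k\tau T_k).$$
Thus $u^k_\tau$ is the flow of $X_k.$ By \eqref{har} and the Cauchy estimates
for $\varphi_k^{-1},$
\begin{equation}\label{temp}
|X_k|\le C\eps_k/d\circ\varphi_k\le Cd^{-1/\eta}.
\end{equation}
Passing to a subsequence, $X_k\to X.$ Locally uniformly in $(z,\tau),$
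\begin{equation}\label{shift}
d(\varphi_k(z)+\eps_k\tau T_k)=d(\varphi_k(z))+\eps_k(\im\tau+o(1)).
\end{equation}
By \eqref{har} and \eqref{shift}, the maps $\tau\mapsto u^k_\tau(z)$ are
eventually defined on any compact subset of $\{\im\tau>-c\,d(z)^{1/\eta}\}.$
Their limits take the value $z$ at $0,$ hence map into $D,$ and they are
integral curves of $X.$ So $u_\tau=\lim u^k_\tau$ is defined for
$\im\tau\ge0,$ and $u_t\in\Aut(D)$ for real $t.$

Note that $X\not\equiv0.$ Otherwise $u^k_{4i}\to\mathrm{id}.$ Then
$z^k=u^k_{4i}(w^k)$ with $w^k\to z^0,$ and \eqref{shift} gives
$\eps_k\ge(4+o(1))\eps_k.$

{\it Step 2: the Jacobian.} Write $\eps=\eps_k$ and $\ell=\log(1/\eps),$ with
$k$ large. The map $\phi(\tau)=u^k_\tau(z^k)$ is defined on the disc
$|\tau-4i\ell^4|<4\ell^4+1/2,$ because
$$d(q_k+\eps\tau T_k)=\eps(1+\im\tau)+O(\eps^2|\tau|^2).$$
Let $\Delta=\{|\tau|\le\ell^2,\ \im\tau\ge0\}.$ For $\tau\in\Delta,$ the
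pseudohyperbolic distance from $0$ to $\tau$ in that disc is at most
$1-c(1+|\tau|)^{-2}.$ So, by \eqref{hopf},
\begin{equation}\label{depth}
d(\phi(\tau))\ge c(1+|\tau|)^{-C},\quad\tau\in\Delta.
\end{equation}
Consider the harmonic function
$$h(\tau)=\log|J\varphi_k(\phi(\tau))|-\log|J\varphi_k(z^k)|
=-\log|Ju^k_\tau(z^k)|.$$
The Cauchy estimates for $\varphi_k$ at $\phi(\tau)$ and for $\varphi_k^{-1}$
at $q_k$ give $h\le C\ell$ on $\Delta.$ We claim that, with $C$ independent of
$k,$
\begin{equation}\label{real}
h(t)\le C\log(2+|t|),\quad-\ell^2\le t\le\ell^2.
\end{equation}
The harmonic measure of the circular part of $\partial\Delta$ at $is$ is at
most $Cs/\ell^2.$ Thus \eqref{real} implies that
$h(is)\le C\log(2+s)+Cs/\ell,$ and \eqref{jac} follows as $k\to\infty.$

To prove \eqref{real}, put $w=\phi(t),$ $\rho=d_D(w)/2$ and
$$\Psi(\zeta)=\varphi_k(w+\rho\zeta),\quad\zeta\in\B,$$
where $\B$ is the unit ball. Then $\Psi(0)=q_k+\eps tT_k.$ By \eqref{har} and
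\eqref{depth},
\begin{equation}\label{two}
\eps\ell^{-C}\le d\circ\Psi\le\eps^c\quad\mbox{on }\B.
\end{equation}
On $\frac34\B$ we have $|\Psi'|\le C\omega(\eps^c)=o(1),$ so
$Q=\partial r(\Psi)T_k$ is close to $i/2.$ All the derivatives of $r\circ\Psi$
and of $\theta=\arg Q$ are bounded there, uniformly in $k$ and $t.$ By
\eqref{two} and interpolation, the $C^2$ norm of $r\circ\Psi$ is $O(\eps^c).$
Lemma \ref{angle} and another interpolation show that
$\partial\bar\partial\theta=O(\eps^c)$ in $C^2(\frac12\B).$ Solving the
$\partial\bar\partial$-equation, we find a uniformly bounded holomorphic
function $g$ on $\frac14\B$ with $g(0)=0$ and
\begin{equation}\label{g}
\|\theta+\im g-\theta(0)\|_{C^1(\frac14\B)}=O(\eps^c).
\end{equation}
Since $\theta(0)=\pi/2+O(\eps\ell^2),$ we have $\re(Qe^g)=O(\eps^c).$

Now put $\widehat\Psi=\Psi-\eps te^gT_k.$ Then $\widehat\Psi(0)=q_k$ and
$$d\circ\widehat\Psi=d\circ\Psi+O(\eps^{1+c}\ell^2+\eps^2\ell^4)>0
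\quad\mbox{on }\tfrac14\B,$$
by \eqref{two}. The Cauchy estimates for $\varphi_k^{-1}\circ\widehat\Psi$
give $|J\widehat\Psi(0)|\le C|J\varphi_k(z^k)|.$ On the other hand,
$$J\widehat\Psi(0)=\rho^nJ\varphi_k(w)\,(1-\eps t\,g'(0)e),\qquad
e=\Psi'(0)^{-1}T_k=\frac{X_k(w)}{\eps\rho}.$$
Here $|e|\le\ell^C/\eps,$ by \eqref{temp} and \eqref{depth}. Since $\theta$ is
a smooth function of $\Psi,$ its derivatives at $0$ along $e$ and $ie$ are
$O(|\Psi'(0)e|)=O(1).$ Hence \eqref{g} gives $|g'(0)e|\le C+C\eps^c|e|,$ and
so $\eps t\,g'(0)e=o(1).$ Thus $h(t)\le C-n\log\rho,$ and \eqref{real} follows
from \eqref{depth}.

{\it Step 3: the orbits leave.} Let $\{\im\tau>-y(z)\}$ be the largest
half-plane on which $u_\tau(z)$ is defined in $D.$ The function
$y:D\to(0,\infty]$ is lower semicontinuous, and
\begin{equation}\label{y}
y\circ u_\tau=y+\im\tau,\qquad|X|\le\omega(d)/y.
\end{equation}
Moreover, {\it $y$ is superharmonic or identically $\infty$ on every analytic
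disc.} Indeed, let $\psi$ be a closed analytic disc in $D$ and $g$ a
polynomial with $\im g<y\circ\psi$ on $\partial\D.$ The maps
$\zeta\mapsto u_{-\beta g(\zeta)}(\psi(\zeta)),$ $0\le\beta\le1,$ send
$\partial\D$ into a fixed compact subset of $D.$ By the continuity principle
they are all defined on $\overline\D,$ so $\im g<y\circ\psi$ there.

By \eqref{jac} and the inverse function theorem, $u_{is}(D)$ contains the ball
of radius $cs^{-C}$ about $u_{is}(z^0).$ On this ball $y\ge s.$ Suppose that
$u_{is_j}(z^0)\to w\in D$ for some $s_j\to\infty.$ The minimum principle on
the complex lines through $u_{is_j}(z^0)$ gives $y\ge cs_j/\log s_j$ on a
fixed ball about $w.$ By \eqref{y}, $X=0$ on that ball, which contradicts
Step 1. So $u_{is}(z^0),$ and with it every orbit, approaches $\partial D.$ In
particular, $X$ has no zeros in $D,$ and $y$ is finite.
\smallskip

\noindent{\it Proof of Proposition \ref{reg}.} We use standard facts on
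holomorphic functions $h$ with $|h|\le Md^{-N}$ (cf.
\cite[Chapter VII]{BER}). The restrictions of $h$ to $\{d=\eps\}$ converge to
a distribution on $\partial D,$ and $|\int_{d=\eps}h\chi|\le C_{\chi,N}M$ for
$\chi\in C^\infty(\overline D).$ This distribution can be restricted to the
curves cut out by parallel transversal complex lines. The restriction is the
boundary value in the slice, and it depends continuously on the line.

{\it Step 1: weak tangency.} The operators $U_tf=Ju_t\cdot f\circ u_t$ form a
unitary group on $L^2(D).$ Let $f,g$ be holomorphic polynomials. By
\eqref{har}, the functions $U_tf$ and $\partial_tU_tf=U_t\dv(fX)$ are
$O(d^{-N}),$ uniformly for $|t|\le1.$ Hence, by the coarea formula,
$\int_{d>\eps}U_tf\,\bar g\,dV$ converges in $C^1[-1,1]$ as $\eps\to0.$
Differentiating $\langle U_tf,g\rangle=\langle f,U_{-t}g\rangle$ at $t=0$ and
using the divergence theorem, we get
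$$0=\lim_{\eps\to0}\int_{d>\eps}\big(\dv(fX)\bar g+f\,\overline{\dv(gX)}\big)dV
=\lim_{\eps\to0}\int_{d=\eps}\frac{2f\bar g\re Xr}{|\nabla r|}\,dS.$$
The products $f\bar g$ span a dense subspace of $C^\infty(\overline D).$ So the
boundary value of $\re Xr$ is zero.

{\it Step 2: the derivatives of $X$ are almost complex tangential.} We show
that, for $|\beta|=k\ge1,$
\begin{equation}\label{tan}
|\partial r\,\partial^\beta X|\le C\Big(1+\sum_{j<k}|\nabla^jX|+d|\nabla^kX|\Big).
\end{equation}
Work near a boundary point, in linear coordinates in which
$\partial/\partial z_1$ is transversal to the complex tangent space. Extend
the functions $r_{z_j}|_{\partial D}$ to smooth functions $a_j$ such that
$\partial a_j/\partial\bar z_1$ vanishes to infinite order on $\partial D,$ and
put $G=\sum a_jX_j.$ Then $\partial G/\partial\bar z_1$ is smooth up to the
boundary. By Step 1, $\re G$ has zero boundary value in each $z_1$-slice.
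Regularity for the planar Dirichlet problem shows that all the
$z_1$-derivatives of $G$ are bounded, uniformly over the slices. Since
$a_j=r_{z_j}+O(d),$ the Leibniz rule gives \eqref{tan} for
$\partial^k/\partial z_1^k.$ The $k$-th powers of transversal directional
derivatives span all the holomorphic derivatives of order $k,$ so \eqref{tan}
follows by compactness.

{\it Step 3: smoothness.} Fix $k\ge1$ and put
$$M(\lambda)=1+\sup_{d\ge\lambda}d^2|\nabla^kX|.$$
We know that $M(\lambda)\le C\lambda^{-N}$ for some $N.$ Integration along
normals gives $|\nabla^jX|\le CM(\lambda)/d$ on $\{d\ge\lambda\}$ for $j<k.$

Let $Y=\partial^\beta X$ with $|\beta|=k,$ and let $d(z)=\delta\ge\lambda.$ By
\eqref{tan}, $|Yr|\le CM(\lambda/2)/\delta$ on $\{\delta/2\le d\le2\delta\}.$
So the complex integral curve of $Y$ through $z$ stays in this set on the disc
of radius $c\delta^2/M(\lambda/2).$ By the definition of $\omega,$
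$$\delta^2|Y(z)|\le C\omega(\delta)M(\lambda/2).$$
Choose $\delta_0$ so that $\omega(\delta_0)$ is small enough, and use this
estimate for $\delta\le\delta_0.$ We get
$$M(\lambda)\le C_0+2^{-N-1}M(\lambda/2),\quad\lambda>0.$$
Iterating, we obtain $M\le2C_0.$ Thus $\nabla^kX=O(d^{-2})$ for every $k,$
which implies that $X\in C^\infty(\overline D).$ By Step 1, $\re Xr=0$ on
$\partial D.$
\smallskip

\noindent{\it Proof of Proposition \ref{form}.} {\it Step 1: the depth of the
orbit.} Put $H=2\im Xr.$ It is the derivative of $d$ along
$s\mapsto u_{is}(z).$ These curves do not leave $D,$ so $H\ge0$ on
$\partial D.$

Let $\nu$ be the inner unit normal at $\zeta\in\partial D.$ Since $X$ is
holomorphic, the real directional derivatives at $\zeta$ satisfy
$$\partial_\nu(Xr)=-i\,\partial_{i\nu}(Xr)+O(|X(\zeta)|).$$
The vector $i\nu$ is tangent to $\partial D,$ on which $Xr$ is purely
imaginary. Hence $\partial_\nu H(\zeta)=O(|X(\zeta)|),$ and Taylor's formula
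gives
$$H\ge-Cd\,(|X|+d)\quad\mbox{on }D.$$
Put $\phi(\tau)=u_\tau(z^0)$ and $\lambda(s)=d(\phi(is)).$ By \eqref{y},
$|X(\phi(is))|\le\omega(\lambda)/s.$ Therefore
$$(s\lambda)'\ge\lambda\,(1-C\omega(\lambda)-Cs\lambda).$$
Since $\omega(\lambda(s))\to0,$ the function $s\lambda$ increases whenever $s$
is large and $s\lambda$ is small. Thus
\begin{equation}\label{sharp}
\lambda(s)\ge c/s,\quad s\ge1.
\end{equation}

{\it Step 2: a zero of order two.} Let $\widehat\kappa$ be the
Kobayashi--Busemann metric \cite{Kob}, i.e. the largest seminorm not exceeding
$\kappa_D(z;\cdot).$ Holomorphic maps do not increase it, and
$$|v|/\omega(d(z))\le\widehat\kappa(z;v)\le C|v|/d(z).$$
The norms $N_s(v)=\widehat\kappa(\phi(is);u_{is}'(z^0)v)$ decrease as $s$
increases. Since the maps $u_t,$ $t\in\R,$ are automorphisms,
$$\widehat\kappa(\phi(\tau);u'_\tau(z^0)v)=N_{\im\tau}(v).$$
By \eqref{jac} and the boundedness of $u'_{is}(z^0),$ we have
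$N_s(v)\ge cs^{-C}|v|.$ So the volume of the unit ball of $N_s$ grows at most
polynomially. Hence there is a sequence $s\to\infty$ along which the unit balls
of $N_{s/2}$ and $N_s$ have comparable volumes. These are nested symmetric
convex bodies, and therefore $N_{s/2}\le CN_s$ along the sequence.

Take such an $s$ and a unit vector $e,$ and put
$$v=u'_{is}(z^0)^{-1}e,\qquad F(\tau)=u_\tau'(z^0)v.$$
On the disc $|\tau-is|\le s/2$ we have $d\circ\phi\to0$ uniformly as
$s\to\infty.$ So, on this disc, \eqref{sharp} gives
$$|F|\le o(1)N_{s/2}(v)\le o(1)N_s(v)\le o(1)/\lambda(s)=o(s).$$
By the Cauchy estimate, $X'(\phi(is))e=F'(is)=o(1),$ uniformly in $e.$ Also
$X(\phi(is))\to0.$ If $x$ is a limit point of the points $\phi(is)$ along our
sequence, then
$$X(x)=0,\qquad X'(x)=0.$$

{\it Step 3: the quadratic part.} Choose affine coordinates with $x=0$ and
$r=-\im z_1+O(|z|^2),$ and let $e_1=(1,0).$ Write $X=P+O(|z|^3),$ where $P$ is
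holomorphic and homogeneous of degree two. Since $\re Xr=0$ on $\partial D,$
the component $P_1$ is real on $\{\im z_1=0\}.$ Hence $P_1=az_1^2$ with
$a\in\R.$

We need the following consequence of the minimum principle.
\begin{itemize}
\item[$(\dagger)$] If $w\ge0$ is superharmonic on $\{\im\tau>0\}$ and
$w\ge ms$ on the disc $|\tau-is|\le s/10$ for all large $s,$ then
$w\ge cm\im\tau,$ where $c$ is an absolute constant.
\end{itemize}
To see this, compare $w$ with a multiple of the Green function with pole at
$is,$ and let $s\to\infty.$

Let $B_\delta$ be the ball of radius $\delta/2$ about $i\delta e_1.$ Since
$|X|\le C|z|^2,$ we have $y\ge c/\delta$ on $B_\delta$ for all small $\delta.$
Fix a small $\lambda>0$ and $\tilde z$ with $|\tilde z|^2\le c_1\lambda.$ Put
$$\psi(\zeta)=\Big(\zeta,\ \frac{4\zeta^2}{(\zeta+i\lambda)^2}\,\tilde z\Big),
\qquad\tau=-\frac1\zeta-\frac i{2\lambda}.$$
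For $\im\zeta>0$ we have $|\psi(\zeta)|^2\le|\zeta|^2(1+16c_1/\lambda).$ If
$c_1$ is small, it follows that $\psi(\zeta)\in D$ whenever $\im\tau>0.$ Since
$\psi(\zeta)=\zeta e_1+O(\zeta^2),$ the disc $|\tau-is|\le s/10$ is mapped
into $B_{1/s}$ for large $s.$ Apply $(\dagger)$ to $y\circ\psi$ and evaluate
at $\zeta=i\lambda.$ We obtain $y(i\lambda,\tilde z)\ge c/\lambda.$ By
\eqref{y},
$$X(i\lambda,\tilde z)=o(\lambda)\quad\mbox{uniformly for }
|\tilde z|^2\le c_1\lambda.$$
Hence $P(0,\tilde z)\equiv0,$ i.e. $P=z_1(az_1,\ z_1b+A\tilde z).$

Suppose that $a\le0.$ Along the flow of $P$ in time $-is,$ $s\ge0,$ the
quantity $\im(-1/z_1)$ does not decrease, and $\tilde z$ solves a linear
equation. So this flow exists for all $s\ge0$ and preserves $\{\im z_1>0\}.$
As $\delta\to0,$ the fields $\delta^{-2}X(\delta z)$ tend to $P,$ and the
domains $\delta^{-1}D$ tend to $\{\im z_1>0\}.$ Therefore
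$\delta\inf_{B_\delta}y\to\infty.$ Now $(\dagger),$ applied with $\tilde z=0$
and arbitrary $m,$ gives $y(i\lambda e_1)=\infty,$ a contradiction. So $a>0,$
and we replace $X$ by $X/a.$
\smallskip

\noindent{\it Proof of Proposition \ref{type}.} {\it Step 1: the orbit.} Extend
$X$ smoothly to a neighborhood of $0.$ Substitute
$$z=-(1+w,V)/\tau,\qquad\sigma=\log\tau.$$
By \eqref{nf}, for $|w|\le1$ the equation $dz/d\tau=X(z)$ becomes
\begin{equation}\label{sys}
\begin{aligned}
dw/d\sigma&=-w+O\big(|w|^2+R^3/|\tau|\big),\\
dV/d\sigma&=(I-A)V-b+O\big(|w|R+R^3/|\tau|\big),
\end{aligned}
\end{equation}
where $R=1+|V|.$

First let $\tau=ie^\xi$ with real $\xi\ge\xi_0.$ Consider the convex set of
continuous functions with $|w|\le e^{-\xi/2}$ and $|V|\le\xi^n.$ Insert them
into the $O$-terms of \eqref{sys}, and solve the resulting linear equations by
variation of constants. We integrate from $\infty$ on the spectral subspace of
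$I-A$ where the real parts of the eigenvalues are positive, and from $\xi_0$
in all the other components. The new functions are
$O(\xi^{3n+1}e^{-\xi})$ and $O(\xi^{n-1}),$ respectively. If $\xi_0$ is large,
they belong to the same set, and the Schauder--Tychonoff theorem gives a
solution of \eqref{sys} in it.

The corresponding curve satisfies $r(z(is))=-(1+o(1))/s.$ So it lies in $D$
for $s\ge s_0.$ Put $z^*=z(is_0).$ Then $z(\tau)=u_{\tau-is_0}(z^*)$ continues
the curve to $\{\im\tau\ge s_0\}.$ Join $i|\tau|$ to $\tau$ by an arc of the
circle centered at $0.$ Along it $\sigma$ changes by at most $\pi/2.$
Gronwall's inequality for \eqref{sys} shows that $w=O(|\tau|^{-1/2})$ and
$V=O(\log^n|\tau|)$ for all large $\tau$ in this half-plane. Thus, as
$t\to\pm\infty,$
\begin{equation}\label{orb}
(p_t)_1=-1/t+O(|t|^{-3/2}),\qquad|p_t|=O(|t|^{-1}\log^n|t|).
\end{equation}
By $(*),$ it follows that $u_t\to x$ locally uniformly on $D$ as
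$t\to\pm\infty.$

By Proposition \ref{reg}, $2\re Xr=\mu r$ for some
$\mu\in C^\infty(\overline D).$ Comparing the quadratic terms, we get
$\mu=2\re z_1+O(|z|^2).$ Hence
$$\frac{d}{dt}\log d(p_t)=\mu(p_t)=-\frac2t+O(t^{-3/2}),$$
and $d(p_t)\asymp t^{-2}.$

{\it Step 2: contraction.} Let $e(t)=u_t'(z^*)e_0,$ so that
$de/dt=X'(p_t)e.$ By \eqref{nf} and \eqref{orb}, the vector
$E=(t^{1/2}e_1(t),\tilde e(t)),$ formed from the components of $e(t),$
satisfies
$$t\,\frac{dE}{dt}=-\big(\mathrm{diag}(3/2,A)+O(t^{-1/3})\big)E.$$
In the variable $\log t,$ this is a system with constant coefficients and an
exponentially small perturbation. If $Av=\beta v$ with $v\ne0,$ then it has a
solution $t^{-\beta}((0,v)+o(1))$ (cf. \cite[Chapter X]{Har}). But
$u_t'(z^*)\to0,$ so $\re\beta>0$ for every eigenvalue $\beta$ of $A.$
Consequently, all the solutions are $O(t^{-\alpha})$ for some $\alpha>0,$ and
$\|u_t'(z^*)\|\le Ct^{-\alpha}.$

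{\it Step 3: finite type.}\footnote{Discs with a multiple point are used to
detect the type also in \cite{Yu}.} Let $N>4/\alpha$ be an even integer.
Suppose that a holomorphic germ $\gamma(\zeta)=\gamma_k\zeta^k+\cdots,$ with
$k\ge1$ and $\gamma_k\ne0,$ satisfies $r\circ\gamma=O(|\zeta|^{kN}).$ We
shall move $\gamma$ into $D,$ so that it passes through $p_t.$

Choose a real basis $T_1,\dots,T_{2n-1}$ of $\{\im z_1=0\}$ consisting of
vectors with first coordinate $1.$ Then $\partial r(0)T_j=i/2.$ By Lemma
\ref{angle}, the functions $\theta_j=\arg(\partial r(\gamma)T_j)$ satisfy
$\Delta\theta_j=O(|\zeta|^{kN/2-1}).$ So their Taylor polynomials of degree
$kN/2$ are harmonic. Since also $\theta_j=\pi/2+O(|\zeta|^k),$ there are
holomorphic polynomials $g_j=O(\zeta^k)$ with
$$\re\big(e^{g_j}\partial r(\gamma)T_j\big)=O(|\zeta|^{kN/2}).$$
Write $p_t=\sum a_jT_j+ia_0T_1$ with real coefficients. Then
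$a_j=O(|p_t|),$ and $a_0=\im(p_t)_1=O(|p_t|^2)$ by Step 1. Put
$$\psi_t=\gamma+\sum_{j\ge1}a_je^{g_j}T_j+ia_0T_1.$$
Thus $\psi_t(\zeta)=p_t+(\gamma_k+O(|p_t|))\zeta^k+\cdots.$ Expand $r$ to
second order at $\gamma(\zeta),$ and compare with the expansion of $r(p_t)$ at
$0.$ This gives
$$r(\psi_t(\zeta))=r(p_t)+O\big(|\zeta|^{kN}+|p_t||\zeta|^{kN/2}
+|p_t|^2|\zeta|^k+|p_t|^3\big).$$
If $|\zeta|^k\le t^{-\alpha/2},$ the error is $o(t^{-2}),$ by \eqref{orb} and
the choice of $N.$ So $\psi_t$ maps this disc into $D$ for large $t.$

The maps $u_{-t}\circ\psi_t$ are uniformly bounded. Their $k$-th Taylor
coefficient is $u_t'(z^*)^{-1}(\gamma_k+o(1)),$ which has norm at least
$ct^\alpha.$ The Cauchy estimate gives $t^\alpha\le Ct^{\alpha/2},$ which is
false for large $t.$ Hence the type of $x$ does not exceed $N.$
\smallskip

\noindent{\it Proof of Theorem \ref{main}.} By Proposition \ref{reg}, the maps
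$u_\tau,$ $\im\tau\ge0,$ extend to smooth injective maps
$\overline D\to\overline D.$ For real $\tau$ they are diffeomorphisms of
$\overline D,$ holomorphic on $D,$ and so they preserve the type. Finite type
is an open condition \cite{DA}. Thus it is enough to prove that
$u_t(\zeta)\to x$ as $t\to+\infty$ for every $\zeta\in\partial D.$

Suppose that $X(\zeta)\ne0.$ The map $\tau\mapsto u_\tau(\zeta),$ $\im\tau>0,$
is a nonconstant limit of holomorphic maps into $D.$ Hence $u_i(\zeta)\in D,$
and
$$u_i(u_t(\zeta))=u_t(u_i(\zeta))\to x=u_i(x).$$
Since $u_i$ is continuous and injective on $\overline D,$ we get
$u_t(\zeta)\to x.$

It remains to show that the zero set $Z\subset\partial D$ of $X$ is $\{x\}.$
By \eqref{y}, $|X|\le C/s$ on $u_{is}(\overline D).$ So $Z$ is the
intersection of the decreasing family of continua $u_{is}(\overline D),$ and
it is connected. If $Z\ne\{x\},$ it therefore contains a point $\zeta\ne x$ of
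finite type.

We exclude this by an argument in the spirit of S. Bell \cite{Bel}. Let $\Pi$
be the Bergman projection. By the subelliptic estimate at $\zeta$ \cite{Cat}
and local regularity \cite{Koh}, there are arbitrarily small neighborhoods
$O'\Subset O$ of $\zeta$ and an integer $m$ such that
\begin{equation}\label{loc}
\|\Pi\chi\|_{C^1(\overline D\cap O')}\le
C\big(\|\chi\|_{W^m(D\cap O)}+\|\chi\|_{L^2(D)}\big).
\end{equation}
We take $x\notin\overline O.$ By Bell's lemma \cite{Bel}, the constant $1$
belongs to $\Pi(W_0^m(D)).$ So \eqref{loc} provides $\chi\in C_0^\infty(D)$
such that $f=\Pi\chi$ does not vanish at $\zeta.$

We have $U_tf=\Pi U_t\chi.$ The functions $U_t\chi$ have constant $L^2$ norm,
and their supports tend to $x$ as $t\to\pm\infty.$ Hence $U_tf\to0$ pointwise
in $D.$ By \eqref{loc}, these functions are bounded in
$C^1(\overline D\cap O')$ for large $|t|.$ Thus
$$Ju_t(\zeta)f(\zeta)=U_tf(\zeta)\to0\quad\mbox{as }t\to\pm\infty.$$
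This is impossible, since $u_t(\zeta)=\zeta$ implies that
$Ju_t(\zeta)Ju_{-t}(\zeta)=1.$
\smallskip

\noindent{\it Proof of Corollary \ref{cor}.} A nonconstant analytic disc in
$\partial D$ consists of points of infinite type and has positive
two-dimensional measure. So $(*)$ holds in (a), and Theorem \ref{main}
applies. In (b) and (c), the group $\Aut(D)$ is not compact, and $D$ is of
finite type by Theorem \ref{main}. For smooth bounded pseudoconvex domains of
finite type, the assertions (b) and (c) are the theorems of \cite{BP} and
\cite{Z2}, respectively.

\end{document}
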